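\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newcommand{\R}{\mathbb R}
\newcommand{\ret}{\operatorname{ret}}
\newcommand{\adv}{\operatorname{adv}}
\newcommand{\D}{\mathsf D}
\newcommand{\Pf}{\smallskip\noindent{\bf Proof. }}

\begin{document}
\title[]{Nonradiative solutions of the focusing energy critical $3+1$ dimensional wave equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
We study bounded global solutions of the focusing quintic wave equation which radiate no energy in either time direction. We prove that such a solution is smooth and is asymptotic at infinity to an explicit sum of boosted multipoles. If the moments of these leading multipoles are constant in time, the solution is a single solitary wave. Nothing is assumed about the number, profiles, scales or velocities of the solitons. In particular, a bounded global solution issued from a localized perturbation of a superposition of solitary waves with distinct velocities radiates, unless it is itself a solitary wave.

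\section{Introduction}
We consider, without any symmetry, the equation
\begin{equation}\label{main}
\Box u:=\partial_{tt}u-\Delta u=u^5\quad\text{in }\R\times\R^3 .
\end{equation}
Solutions have $\vec u\in C_t(\dot H^1\times L^2)$ and $u\in L^5_{t,loc}L^{10}_x$. A \emph{solitary wave} is a Lorentz transform of a solution $Q\in\dot H^1$ of $-\Delta Q=Q^5$. We call $u$ \emph{nonradiative} if it is global, bounded in $\dot H^1\times L^2$, and
\[
\lim_{t\to\pm\infty}\int_{|x|>|t|-R}|\nabla_{t,x}u|^2\,dx=0\quad\text{for every }R .
\]
Our starting point is the resolution theorem in the recent preprint of Chen, Holmer and Shen \cite[Theorem 2.4]{CHS}, which refines \cite{DJKM}. When the radiation vanishes it reads as follows.

\begin{thmA}
Let $u$ be nonradiative. There are distinct velocities $\beta_1,\dots,\beta_J$, $|\beta_j|<1$, with the following property. Every sequence $t_n\to\infty$ has a subsequence along which $\vec u(t_n)$ is, up to $o(1)$ in $\dot H^1\times L^2$, a finite sum of data of nonzero solitary waves with fixed profiles $Q^i$, velocities $\beta_{j(i)}$, scales $\lambda_{i,n}=o(t_n)$ and centers $a_{i,n}=\beta_{j(i)}t_n+o(t_n)$. For $i\ne l$ one has $\frac{\lambda_{i,n}}{\lambda_{l,n}}+\frac{\lambda_{l,n}}{\lambda_{i,n}}+\frac{|a_{i,n}-a_{l,n}|}{\lambda_{i,n}}\to\infty$.
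\end{thmA}

Write $X=(t,x)$. The future \emph{rays} are $\Gamma_j=\{(t,\beta_jt):t>0\}$. Reversing time gives the past rays. Let $\vartheta(X)$ be the distance from $X$ to the union of all rays, divided by $|X|$. Let $(\tau_j,x_j)$ be the rest frame of $\Gamma_j$, and $r_j=|x_j|$.

A \emph{multipole field of degree $-n$} is a function $\psi$, smooth off the rays, which is given for $t>-|x|$ by a finite sum
\begin{equation}\label{mult}
\psi=\sum_{j=1}^J\psi_j,\qquad \psi_j=\sum_{\ell\ge0}Y_{j\ell}(\nabla_{x_j})\,\frac{(\tau_j+r_j)^{\ell+1-n}}{r_j},
\end{equation}
and for $t<|x|$ by the analogous formula for the past rays. Here $Y_{j\ell}$ is a homogeneous harmonic polynomial of degree $\ell$. The corresponding term is a multipole of order $\ell$ with moment $\tau_j^{\ell+1-n}$. We call it \emph{growing} if $\ell>n-1$, \emph{stationary} if $\ell=n-1$, and \emph{transient} if $\ell<n-1$. The tail of a solitary wave is a stationary term. Our main result is the following.

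\begin{theorem}\label{th}
Let $u\not\equiv0$ be nonradiative. Then $u\in C^\infty(\R^4)$. There is a nonzero multipole field $\phi$ of degree $-m\le-1$, without growing terms, such that for every $\epsilon>0$
\[
|u-\phi|+|X||\nabla_{t,x}(u-\phi)|\lesssim_\epsilon|X|^{-m-1/2}\quad\text{when }\vartheta\ge\epsilon,\ |X|\ge1 .
\]
If $\phi$ has no transient term, then $u$ is a solitary wave. If transient terms occur, they occur at two or more velocities. In particular $u$ is a solitary wave when $m=1$, and when only one $\phi_j$ is nonzero.
\end{theorem}

By the Kelvin transform, every nonzero stationary solution decays like $|x|^{-m(Q)}$ for an integer $m(Q)\ge1$.

\begin{corollary}\label{cor}
Let $u$ be a bounded global solution whose initial data are the sum of $(h_0,h_1)$ and of the data of finitely many nonzero solitary waves, with distinct velocities and arbitrary profiles $Q^i$. Assume $|h_0|+|x||h_1|=o(|x|^{-\min_im(Q^i)})$ as $|x|\to\infty$. Then either $u$ is a solitary wave, or its free radiation is nonzero in at least one time direction.
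\end{corollary}

In the radial case, rigidity of this kind is the core of soliton resolution. See Duyckaerts, Kenig and Merle \cite{DKM} for \eqref{main}, and Jia, Liu and Xu \cite[Theorem 4.1]{JLX} for the defocusing equation with a potential. Those proofs need only one light cone. They use that $ru$ solves a one dimensional equation, and that the stationary solutions near infinity form a one parameter family. Without symmetry, solitons can move and collide, their profiles are not classified, and their tails can be multipoles of any order. The nonradial results closest to ours are these. Solutions with the compactness property are solitary waves \cite[Corollary 1.6]{CHS}. Lei, Ren and Yang \cite{LRY} treat compactly supported perturbations of a single solitary wave. Martel and Merle \cite{MM} proved that a collision of two ground states in dimension five is inelastic, except in one case of cancellation. Multi-solitons in dimension three were constructed by Kadar \cite{Ka}. Theorem \ref{th} allows excited and degenerate profiles, bubble towers, and any number of bubbles at each velocity.

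One expects every nonradiative solution to be a solitary wave. \emph{We do not prove this in full.} The case left open is that in which, at the leading order of the far field, several clusters of bubbles have moments decaying like exact integer powers of $t$, and the waves they emit cancel in every direction.

The proof has three parts. First, we compare the retarded and advanced representations of $u$, and show that $u$ obeys the estimates of an elliptic equation away from the bubbles. Second, we determine the far field. Here we use the monotonicity formula in self-similar variables (cf.\ \cite{DJKM}) and a convexity inequality modelled on Sundman's inequality in celestial mechanics. Third, we show that the tails of two clusters cannot interact without radiating. If nothing is radiated, a certain period integral of the tails is a rational function of the complexified direction. We show that it has a branch point. This step is inspired by Aks's theorem that scattering implies production \cite{Aks}, and it borrows the Froissart--Gribov computation of discontinuities. Unique continuation from infinity \cite{ASS} finishes the proof.

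Section 2 collects technical lemmas and Section 3 proves regularity. Section 4 constructs the far field, Section 5 studies the radiation of multipoles, and Section 6 proves the main result. Two estimates are deferred to Appendices A and B.

\section{Some technical lemmas}
From now on $u\not\equiv0$ is nonradiative and constants may depend on $u$. We state results for the future rays; the past is symmetric. Put
\[
\partial=\nabla_{t,x},\quad e=|\partial u|^2+u^6,\quad Z_j=\partial_t+\beta_j\cdot\nabla,\quad S=t\partial_t+x\cdot\nabla+\tfrac12 .
\]
Let $\Sigma_j(t)=\{|x-\beta_jt|\le c_0t\}$, with $c_0$ so small that these sets are disjoint and lie strictly inside the light cone. By Theorem A,
\begin{equation}\label{A}
\int_{\{\vartheta\ge\epsilon\}}e(t)\,dx\to0,\qquad \|Z_ju(t)\|_{L^2(\Sigma_j(t))}\to0\qquad(t\to\infty).
\end{equation}
Fix a small $\epsilon_0$, and let $d_0(t,x)$ be the largest $r$ with $\int_{B(x,r)}e(t)\le\epsilon_0$. Then $d_0\lesssim1+|X|$, and $d_0\gtrsim_\epsilon1+|X|$ where $\vartheta\ge\epsilon$ or $|t|\le1/\epsilon$. Along a subsequence as in Theorem A we have $d_0(t_n,x)\approx\min_i(\lambda_{i,n}+|x-a_{i,n}|)$.

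Let $\mathcal L=\frac12(u_t^2-|\nabla u|^2)+\frac16u^6$ and $\langle\partial a,\partial u\rangle=a_tu_t-\nabla a\cdot\nabla u$. For a cutoff $a$, direct computation gives
\begin{align}
\frac d{dt}\int a\,(u_tZ_ju-\mathcal L)&=\int Z_ju\,\langle\partial a,\partial u\rangle&&\text{if }Z_ja=0,\label{idZ}\\
\frac d{dt}\int a\,(u_tSu-t\mathcal L)&=\int Su\,\langle\partial a,\partial u\rangle&&\text{if $a$ has degree }-1.\label{idS}
\end{align}

\begin{lemma}\label{pers}
Let $t\ge1$, $x\in\Sigma_j(t)$ and $t/2\le t'\le2t$. Suppose that $Z=Z_j$ and $X'-X$ is parallel to $(1,\beta_j)$, or that $Z=t^{-1}S$ and $X'$ is parallel to $X$. Then
\[
d_0(X')\lesssim d_0(X)+\Big|\int_t^{t'}\|Zu(\tau)\|_{L^2(\Sigma_j(\tau))}d\tau\Big| .
\]
\end{lemma}
\Pf Otherwise there are sequences for which the right side is $o(r_n)$, where $r_n=d_0(X_n')$. Then $t_n\to\infty$ and $x_n/t_n\to\beta_j$. Let $\chi$ be a cutoff to $B(x_n,\eta r_n)$, transported along the lines in the statement. Put $H=\int\chi(u_tZu-\mathcal L)$. By \eqref{idZ} or \eqref{idS}, $H(t_n)-H(t_n')\to0$. The term $u_tZu$ contributes $O(\eta)+o(1)$ at both times, by \eqref{A}. Hence $|H(t_n')|\le C\epsilon_0+O(\eta)+o(1)$.

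At time $t_n$ use Theorem A. A bubble of scale $o(r_n)$ contributes the value of $\chi$ at its center times $\frac13\sqrt{1-|\beta_j|^2}\int|\nabla Q|^2$. The other bubbles contribute an amount that tends to $0$ with $\eta$. Since $d_0(X_n)=o(r_n)$, there is a bubble of scale $o(r_n)$ where $\chi=1$. So $H(t_n)\ge c>0$ with $c$ independent of $\epsilon_0$, a contradiction.\qed

\smallskip
By \eqref{A}, for each $\eta>0$ and all large $t$,
\begin{equation}\label{slow}
d_0\big(X+(t'-t)(1,\beta_j)\big)\le Cd_0(X)+\eta|t'-t| .
\end{equation}
It follows that $d_0(X')\lesssim d_0(X)+|X-X'|$ for all $X,X'$. So $d_0$ is comparable to a $1$-Lipschitz function $d$. We fix a small $c$, a Whitney cover by spacetime balls $B_i=B(Y_i,cd(Y_i))$, and a subordinate partition of unity. On $100B_i$, $u$ agrees with a small solution of \eqref{main}. Thus its $L^5L^{10}$ norm there is small. So are the $L^6$ norm of $u$ and the $L^2$ norm of $u/|x-x_0|$ on the part in $100B_i$ of any light cone with vertex $(t_0,x_0)$, by the flux bound and the Sobolev and Hardy inequalities.

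\begin{lemma}\label{count}
For any $X$ and $r>0$, the points $Y$ with $d(Y)\le r$ which are within $r$ of the light cone of $X$ can be covered by $O(1)$ balls of radius $r$.
\end{lemma}
\Pf Let $A$ be large. We may assume $|Y|\ge Ar$, so that $Y$ is at a large time and close to a ray. Fix the ray and the half cone, and write $Y=(t,\beta_jt+y)$. Any two such points satisfy $|t-t'|\lesssim|y-y'|+r$. In particular their times are within a factor $2$.

Take an $Ar$-separated set $\mathcal S_0$ of these points, with diameter $D_0$ in the variable $y$. Cover it by $O(1)$ sets of diameter $D_0/10$, let $\mathcal S_1$ be the most numerous, with diameter $D_1$, and continue. If $\mathcal S_0$ is large we obtain many sets $\mathcal S_i$ with $D_i\gtrsim Ar$. Let $(t_*,y_*)$ lie in the last one, and choose $y_i\in\mathcal S_i$ with $|y_i-y_*|\ge D_i/2$. The balls $B(y_i,D_i/4)$ are disjoint. By \eqref{slow}, each carries energy at least $\epsilon_0$ at time $t_*$. So their number is bounded.\qed

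\smallskip
Let $\ret$ and $\adv$ be the retarded and advanced inverses of $\Box$.

\begin{lemma}\label{point}
We have $u=\ret(u^5)=\adv(u^5)$ and $|u|\lesssim d^{-1/2}$.
\end{lemma}
\Pf The integral of $|u|^5$ over the part of a light cone in a Whitney ball of radius $r$ is $O(r^{1/2})$. By Lemma \ref{count}, the points at distance at least $R\ge cd(X)$ from $X$ therefore contribute $O(R^{-1/2})$ to Kirchhoff's formula for $\ret(|u|^5)(X)$. In Duhamel's formula from time $t_0$, the free part tends to $0$ locally as $t_0\to-\infty$, by Huygens' principle and \eqref{A}. This gives the first identity, and the second is symmetric.

Consequently $|u|\le Cd^{-1/2}+\mathcal K|u|$, where $\mathcal Kg(X)$ is the part of $\ret(u^4g)(X)$ coming from $|x'-x|\le cd(X)$. The small bounds on cones give $\mathcal K(d^{-1/2})\le\frac12d^{-1/2}$. By Strichartz estimates, $\mathcal K$ is a contraction for the norm $\sup_i\|g\|_{L^5L^{10}(B_i)}$. Iterating the inequality proves the bound.\qed

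\section{Regularity away from the bubbles}
\begin{proposition}\label{reg}
$u$ is smooth and $|\partial^\alpha u|\lesssim_\alpha d^{-1/2-|\alpha|}$.
\end{proposition}
\Pf Let $u_N=P_Nu$ be the spacetime Littlewood--Paley pieces, and put
\[
p(X,N)=d(X)^{-3/2}\|u_N\|_{L^2(B(X,cd(X)))}\lesssim(Nd(X))^{-1}\qquad(Nd(X)\ge1).
\]
By Bernstein's inequality it suffices to show that $p(X,N)\lesssim_MT^{-M}$ whenever $Nd(X)\ge T$. Fix $M$ and a large $T$. Errors $O(T^{-\infty})$ are called negligible.

\emph{Step 1. Wells.} A pair $(Z,r)$, with $Z=(t_Z,z)$, is an \emph{$h$-well} if
\[
T^a\le r/h\le T^{1/100},\qquad d(Z)\le r,\qquad \int_{r\le|x-z|\le r(r/h)^{10}}e(t_Z)\,dx\le\epsilon_0 .
\]
By the pigeonhole principle there is $a=a(u)>0$ such that every $Z$ with $d(Z)\le T^ah$ is the center of an $h$-well. Take constants $1\ll C_0\ll C_1\ll\cdots$. Let $\Omega_k(h)$ be the union of the balls $B(Z,C_kr)$ over all $h$-wells and of the \emph{early region} $\{|Y|+d(0)\le C_kT^{1/2}h\}$.

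This set increases with $h$. Indeed, if $h'\le h$, an $h'$-well with $r\ge T^ah$ is an $h$-well, and one with $r<T^ah$ has the same center as a larger $h$-well. Outside $\Omega_k(h)$ we have $d>T^ah$, and inside it $d\lesssim_kT^{1/2}h$. Set
\[
p_k=\sup\{p(X,N):X\notin\Omega_k(16^k/N)\}\lesssim1,\qquad p_*=p_k+T^{-M}.
\]
We shall prove $p_{k+1}\lesssim T^{-a/2}p_k+T^{-M}$. Finitely many iterations then give the claim.

Fix $N$, $h=16^{k+1}/N$ and $X\notin\Omega_{k+1}(h)$. Write $d=d(X)$. We may assume $Nd\le T^M$. Call $B_i$ \emph{bad} if $10B_i$ meets $\Omega_k(h)$, and let $\zeta$ be the sum of the partition functions of the bad balls. Then $\zeta=0$ on $B=B(X,2cd)$. By Lemma \ref{count}, the bad balls meeting the light cone of $B$ form a bounded set. So, for $G=\ret$ and for $G=\adv$,
\begin{equation}\label{rep}
u_N=G\big((1-\zeta)P_Nu^5\big)-G\big([\Box,\zeta]u_N\big)\quad\text{on }B .
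\end{equation}
Let $\varphi$ be a cutoff supported in $B$ and equal to $1$ on $\frac34B$. Let $\tilde P_N$ be a fattened projection. We measure both sides of \eqref{rep} in the norm $d^{-3/2}\|\tilde P_N(\varphi\,\cdot)\|_{L^2}$. This controls $p(X,N)$ up to a negligible error.

\emph{Step 2. The first term.} Let $B_i$ be a good ball, of radius $r_i\gtrsim T^a/N$. On $10B_i$ we have $p(\cdot,N')\le p_k$ for all $N'\ge N/16$. Moreover $P_Nu^5=P_N(u^5-(P_{\le N/32}u)^5)$ and $|u|\lesssim r_i^{-1/2}$. Summing over $N'\le T^MN$, and using the energy bound for larger $N'$, we get $\|P_Nu^5\|_{L^1L^2(B_i)}\lesssim p_*\log T$.

By Lemma \ref{count}, $O(1+d/r)$ balls of radius about $r$ meet the light cone of $B$. By the energy estimate, those within $T^{2M}d$ of $X$ contribute at most
\[
(Nd)^{-1}\sum_{T^a/N\lesssim r\lesssim T^{2M}d}(1+d/r)\,p_*\log T\lesssim T^{-a/2}p_*,
\]
the sum being dyadic. The others contribute $O(T^{-M})$, as in Lemma \ref{point}.

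\emph{Step 3. Distant commutators.} The commutator is supported in good balls $B_i$ which meet bad ones. There it is $O(N^3r_i^{1/2}p_*)$, by Bernstein's inequality. Put $R_i=|X-Y_i|\gtrsim d$. By Kirchhoff's formula, $B_i$ contributes $O((Nr_i)^{7/2}(NR_i)^{-1/2}p_*)$ to $d^{1/2}|u_N|$. Call $B_i$ \emph{distant} if $NR_i\ge(Nr_i)^9$. By Lemma \ref{count}, all distant balls together contribute $O(T^{-a}p_*)$.

\emph{Step 4. The other commutators.} Consider the remaining balls which meet the light cone of $B$. If none is adjacent to a well, use $G=\adv$ when $t\ge0$ and $G=\ret$ when $t<0$. That half cone avoids the early region, and we are done.

Otherwise, among the wells adjacent to these balls, take one $(Z,r)$ of essentially maximal radius. Then $|X-Z|\lesssim_kr(r/h)^8\le T^{1/10}h$. So $Z$ and $X$ are at large times and close to one ray $\Gamma_j$, and both half cones of $B$ avoid the early region. All remaining balls have $d(Y_i)\lesssim_kr$ and $|Y_i-Z|\lesssim_kr(r/h)^8$. Apply \eqref{slow} to move $Y_i$ to time $t_Z$, and use that the annulus of the well has small energy. We find that $Y_i$ lies within $C_k'r+C\eta|t_i-t_Z|$ of the timelike line $Z+\R(1,\beta_j)$.

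Now $|X-Z|\ge C_{k+1}r$, and $Z$ is within $C_k'r+Ccd$ of the light cone of $X$. Take $c$, $\eta$ and $C_k'/C_{k+1}$ small. Then the remaining balls lie within a small multiple of $|X-Z|$ of the two points $Y^\pm$ where that line meets the light cone of $X$. The null lines through $X$ and $Y^\pm$ make an angle bounded below. By nonstationary phase, the retarded and advanced contributions $A^-$, $A^+$ of these balls to $\tilde P_N(\varphi u_N)$ have their spectra, up to negligible errors, in disjoint narrow cones around the two conormals. So they are orthogonal up to a negligible error. By \eqref{rep},
\[
\tilde P_N(\varphi u_N)=A^-+E^-=A^++E^+,
\]
where $E^\pm$ were estimated in Steps 2 and 3. Hence $\|A^\pm\|\le\|E^+\|+\|E^-\|$ up to a negligible error, which completes the proof.\qed

\smallskip\noindent{\bf Remarks.} We shall repeatedly use the following \emph{interpolation}. Suppose all derivatives of $v$ are bounded on a unit ball, and $|\int v\varphi|\le\eta\|\varphi\|_{C^K}$ for test functions $\varphi$ and some fixed $K$. Then $|\partial^\alpha v|\lesssim\eta^{1-\kappa}$ on the half ball, for every $\kappa>0$.

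\section{Existence of the far field}
Let $w$ be $u$, or a derivative of $u$ in a constant direction, and let $F=\Box w$. For $\omega\in S^2$ choose an oriented orthonormal basis $(e_1,e_2,\omega)$, and put
\[
\nu=e_1+ie_2,\qquad s=t-\omega\cdot x,\qquad y=\nu\cdot x .
\]
Every function $h(s)y^n$ is a free wave. Let $\chi$ be homogeneous of degree $0$, equal to $1$ near the future rays, and supported in a narrow conic neighborhood of them. For $s\ge1$ define
\[
a_n(s)=\int_{\R^3}(\chi F)(s+\omega\cdot x,x)\,y^n\,dx .
\]
Then
\begin{equation}\label{mom}
a_n^{(n+1)}(s)=-\int_{\R^3}\partial_t^{n+1}\big((1-\chi)F\big)(s+\omega\cdot x,x)\,y^n\,dx .
\end{equation}
To see this, pair $\Box\partial_t^{n+1}w$ with $h(s)y^n$ times a cutoff to $|X|\le R$, where $h\in C_c^\infty(0,\infty)$. In the boundary term containing $h'$, integrate by parts once more in $t$. By Proposition \ref{reg}, all boundary terms are $O(R^{-1/2})$.

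\begin{lemma}\label{runge}
Consider boundedly many rays $x=\xi_jt$, with $|\xi_j|\le\beta_*<1$ and $|\xi_j-\xi_l|\ge\varsigma$. Let $\Psi$ be smooth, solve $\Box\Psi=0$ near these rays, and vanish near them unless $t\approx1$. For every $M$ there is a sum $H=\sum h_i(s)y^{n_i}$ of $O_M(1)$ terms, with various $\omega$ and with $h_i$ supported in $s\approx1$, such that $\Psi-H$ vanishes to order $M$ on each ray. The $h_i$ are obtained from the jets of $\Psi$ on the rays by linear differential operators whose coefficients are powers of $s$, of size $O(\varsigma^{-C(M)})$. For the single ray $x=0$ one has $n_i\le M-1$.
\end{lemma}
\Pf On the $j$th ray, $y/s$ takes a constant value $b_j$. The map $\xi_j\mapsto b_j$ is central projection from $\omega$. So in a fixed large finite set of directions, at least $2M+1$ satisfy $|b_j-b_l|\gtrsim\varsigma$ for all $j\ne l$. In the rest frame of the $j$th ray, $y-b_js=\nu'\cdot x_j$ with $\nu'$ a complex null vector. Different $\omega$ give nonproportional $\nu'$. Hence the functions $(y-b_js)^i$ span the harmonic polynomials of degree $i\le M$.

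If a free wave vanishes to order $i$ on the ray, its Taylor polynomial of degree $i$ in $x_j$ is harmonic. We can therefore raise its order of vanishing by subtracting terms $h(s)(y-b_js)^iP(y/s)$. Here $P$ is the Hermite polynomial equal to $1$ at $b_j$ and to $0$ at the other $b_l$, to order $M$. Induction on $i$ proves the lemma.\qed

\smallskip
Let $\varphi$ be a test function supported in $\{|X|\approx1,\ t\ge-|x|/2\}$ and vanishing near the rays. Put $\varphi_T=T^{-4}\varphi(\cdot/T)$ and $\Psi=\ret\varphi$. Since $w=\adv F$, we have $\int w\varphi_T=T^{-2}\int F\,\Psi(\cdot/T)$. Suppose that, for $|X|\approx T$, we have $|F|\le\mathcal ET^{-2}$ outside tubes of width $\rho T$ around the rays of Lemma \ref{runge}. Suppose also that $|(1-\chi)F|\lesssim\mathcal E|X|^{-2}(T/|X|)^{1/4}$ on the support of $\Psi(\cdot/T)$. Inside the tubes use $\int_{|X|\approx T}|u|^5\lesssim T^{3/2}$, after one integration by parts if $w\ne u$. We obtain
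\begin{equation}\label{formula}
\int w\varphi_T=\sum_iT^{-2-n_i}\int h_i(s/T)\,a_{n_i}(s)\,ds+O\Big(\varsigma^{-C(M)}\big(\mathcal E+\rho^{M-1}T^{-1/2}\big)\|\varphi\|_{C^K}\Big).
\end{equation}

We next record virial identities. Work in the rest frame of a ray. Take now for $\chi$ a radial cutoff in $x/t$, equal to $1$ on $|x|\le\epsilon t$ and supported in $|x|\le2\epsilon t$. With $\Lambda=x\cdot\nabla+\frac12$ and $\mathfrak e=\frac12|\partial u|^2-\frac16u^6$, put
\begin{gather*}
K=\int\chi u_t^2,\quad D=\int\chi u_t\Lambda u,\quad G=\int\chi(\Lambda u)^2,\quad I=\int\chi\big(|x|^2\mathfrak e-\tfrac12u^2\big),\\
L=\int\chi\big(|x|^2|\nabla u|^2+|x|^2u^6+u^2\big),\qquad \mathcal N=K+L/t^2 .
\end{gather*}
For $\epsilon_1\ll\epsilon$ let
\[
\mathcal F(T)=\sup_{T\le|X|\le2T,\ \vartheta\ge\epsilon_1}\big(|X|u^2+|X|^3|\partial u|^2\big).
\]
In error terms, $\mathcal F$ denotes its supremum over $T\approx t$. The usual computation gives
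\begin{equation}\label{vir1}
D'=-K+O(\mathcal F),\qquad I'=-2D+O(t\mathcal F).
\end{equation}
Let $\mathrm{Err}$ denote terms $O(\epsilon^2t^2K+t^2\mathcal F)+\frac d{dt}O(\epsilon^2t^3\mathcal N)$. Multiplying \eqref{main} by $\chi|x|^2u$ and by $\chi|x|^2x\cdot\nabla u$ gives, modulo $\mathrm{Err}$,
\[
\int\chi|x|^2(|\nabla u|^2-u^6)=3\int\chi u^2,\qquad \int\chi\big(|x|^2|\nabla u|^2+2(x\cdot\nabla u)^2\big)=5\int\chi|x|^2\mathfrak e .
\]
Also $\int\chi u\Lambda u=-\int\chi u^2+O(t^2\mathcal F)$. Thus $G$ and $I$ both equal $\frac13\int\chi|x|^2|\nabla u|^2$ modulo $\mathrm{Err}$, and
\begin{equation}\label{vir2}
I=G+\mathrm{Err},\qquad L\le CG+\mathrm{Err}.
\end{equation}
We write $\langle g\rangle_T=\int_1^\infty g(t)b(t/T)\,dt/t$, where $b(\tau)=\tau^{10}(1+\tau)^{-20}$.

\begin{proposition}\label{poly}
There is $\gamma>0$ such that $\langle\mathcal N\rangle_T+\mathcal F(T)\lesssim T^{-\gamma}$ for every ray.
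\end{proposition}
\Pf Put $\mathcal D(T)=T^{-3}\int_{T\le|X|\le2T}(Su)^2dX$ and
\[
f(T)^2=T^{-1/100}+\sup_{T'\ge1}\min(T/T',T'/T)^{1/100}(\mathcal D+\mathcal F)(T').
\]
By \eqref{A} and interpolation, $f\to0$.

\emph{Step 1: $\mathcal F\lesssim f^4$.} Write $f=f(T)$. By Lemma \ref{ell} in Appendix A, there is $a_0>0$ such that $|u|\lesssim T^{-1/2}f^{0.45}$ where $|X|\approx T$ and $d\ge f^{a_0}T$. Lemma \ref{pers}, with $Z=S/t$, shows that the remaining points with $|X|\approx T$ lie in $O(1)$ tubes of width $Cf^{a_0}T$ around rays from the origin.

Choose successively $M_i\ge1+3/a_i$ and $a_{i+1}\le a_i/2$ with $C(M_i)a_{i+1}\le0.01$. After merging tubes a bounded number of times, we may assume for some $i$ that they have width $Cf^{a_i}T$ and separation $\varsigma\ge f^{a_{i+1}}$.

Take $w=u$. By interpolation, the right side of \eqref{mom} is $O(s^{-1/2}f(s)^{4.5})$. Since $f$ varies slowly, $|a_n(s)|\lesssim s^n+s^{n+1/2}f(s)^{4.5}$. So \eqref{formula}, with $M=M_i$ and $\mathcal E\approx T^{-1/2}f^{2.25}$, gives $|\int u\varphi_T|\lesssim T^{-1/2}f^{2.2}\|\varphi\|_{C^K}$. The same holds in the past. Interpolation proves the claim.

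\emph{Step 2.} Let $\varrho=\sqrt{t^2-|x|^2}$ and
\[
\mathcal V=\int\chi\frac t\varrho\Big(\mathfrak e+\frac{u_t\Lambda u}t-\frac{u^2}{4\varrho^2}\Big)-\int\chi\,\mathfrak e .
\]
Use \eqref{idS} with $a=\chi/\varrho$, the identity $\operatorname{div}(X\varrho^{-3}u^2)=2\varrho^{-3}uSu$, and conservation of energy. We get
\begin{equation}\label{mono}
\mathcal V'=-\int\chi\varrho^{-3}(Su)^2+O(\mathcal F/t).
\end{equation}
Expanding $t/\varrho$ gives $\mathcal V=I/(2t^2)+D/t+O(\epsilon^2\mathcal N)$. On the other hand $\int\chi(Su)^2=t^2K+2tD+G$. By \eqref{vir2},
\[
2\mathcal V=t^{-2}\int\chi(Su)^2-K+t^{-2}\mathrm{Err}+O(\epsilon^2\mathcal N),
\]
and $L\le C\int\chi(Su)^2+Ct^2K+\mathrm{Err}$. For small $\epsilon$ we deduce
\begin{equation}\label{V}
\langle\mathcal V\rangle_T+c\langle\mathcal N\rangle_T\le Cf(T)^2 .
\end{equation}
By \eqref{A}, $\langle\mathcal V\rangle_T\to0$. Average \eqref{mono}, sum over all rays, and integrate from $T$ to $T_1$. With Step 1, \eqref{V} and the definition of $f$, this gives
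\[
\int_T^{T_1}f^2\frac{dT'}{T'}\lesssim f(T)^2+\int_T^{T_1}f^4\frac{dT'}{T'}+o(1)\qquad(T_1\to\infty).
\]
Hence $\int_T^\infty f^2dT'/T'\lesssim f(T)^2$ for large $T$, and $f$ decays like a power. By \eqref{mono}, $\langle\mathcal V\rangle_T\ge-C\int_T^\infty f^4dT'/T'$. So \eqref{V} gives the bound on $\mathcal N$.\qed

\begin{lemma}\label{loc}
Suppose that $\langle\mathcal N\rangle_T+\mathcal F(T)\lesssim T^{-\gamma}$ for $\Gamma_j$, and let $\alpha>1-\gamma/2$. Then there is $\delta>0$ such that $d\gtrsim r_j$ and $|u|\lesssim r_j^{-1/2}t^{-\delta}$ at the points of $\Sigma_j(t)$ with $r_j\ge t^\alpha$ and $t$ large.
\end{lemma}
\Pf We have $\int_{T/2}^{2T}\|Z_ju\|_{L^2(\Sigma_j)}dt\lesssim T^{1-\gamma/2}$. Suppose $d(X)\ll r_j$ at a point with $t=T$ and $r_j\ge T^\alpha$. By Lemma \ref{pers} this persists on a dyadic time interval. Then $L\gtrsim T^{2\alpha}$ on average, a contradiction. The same bound on $Z_ju$ upgrades the averaged bound on $L$ to $\|u(t)\|_{L^2(\Sigma_j(t))}\lesssim t^{1-\gamma/2}$. Interpolation finishes the proof.\qed

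\begin{proposition}\label{far}
Either $w$ and its derivatives are $O(|X|^{-\infty})$ on every set $\{\vartheta\ge\epsilon\}$, or there is a nonzero multipole field $\psi$ of degree $-n\le-1$ with the following properties. For some $a>0$,
\[
w-\psi=O(|X|^{-n-1/2})\quad\text{on }\{\vartheta\ge|X|^{-a}\}.
\]
For all $\kappa,\epsilon>0$, $\partial^\alpha(w-\psi)=O(|X|^{-n-1+\kappa-|\alpha|})$ on $\{\vartheta\ge\epsilon\}$.
\end{proposition}
\Pf Let $\gamma(w)$ be the supremum of the $\gamma$ such that $w=O(|X|^{-\gamma})$ on $\{\vartheta\ge|X|^{-a}\}$ for some $a>0$. Proposition \ref{poly} and Lemma \ref{loc} give $\gamma(u)>\frac12$. If $\gamma(w)=\infty$, the first alternative holds by interpolation.

Otherwise take a noninteger $\gamma'$ with $\gamma(w)<\gamma'<\gamma(w)+4\gamma(u)-2$. Then $F=O(|X|^{-\gamma'-2})$ on such a set. By \eqref{mom} and interpolation, $a_n(s)$ is a polynomial of degree at most $n$ plus $O(s^{n+1-\gamma'})$. Apply \eqref{formula} to the rays $\Gamma_j$, with $\rho\approx T^{-a}$ and $M$ large. We get
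\[
\int w\varphi_T=\sum_{1\le i<\gamma'}T^{-i}\langle\mathcal M_i,\ret\varphi\rangle+O(T^{-\gamma'}\|\varphi\|_{C^K}).
\]
By Lemma \ref{runge}, $\mathcal M_i$ is a homogeneous distribution of finite order carried by the rays. On a free wave, $\Delta_{x_j}$ may be replaced by $\partial_{\tau_j}^2$. So we may take $\mathcal M_i$ to be a sum of terms $\tau_j^{\ell+1-i}Y_{j\ell}(\nabla_{x_j})\delta(x_j)$. Thus $\adv\mathcal M_i$ has the form \eqref{mult}.

Interpolation gives $w=\sum_i\adv\mathcal M_i+O(|X|^{-\gamma'+\kappa})$ on $\{\vartheta\ge|X|^{-a'},\ t\ge-|x|/3\}$, if $a'$ is small. The past is symmetric. The two expansions agree where they overlap, and hence on all of $\{|t|<|x|\}$ by analyticity. By the definition of $\gamma(w)$, some term is nonzero and the first such term has $i=\gamma(w)$. In particular $\gamma(u)\ge1$. So $\gamma'$ may be taken larger than $\gamma(w)+1$, which gives the stated errors.\qed

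\smallskip
We call $\psi$ the \emph{far field} of $w$. For the rest of this section assume that $u$ has a far field $\phi$, of degree $-m$.

\begin{lemma}\label{sharp}
For every ray, $\langle\mathcal N\rangle_T\lesssim T^{-\gamma}$ for all $\gamma<1$, and for all $\gamma<2$ if $m\ge2$.
\end{lemma}
\Pf For any $\epsilon_1$ we have $\mathcal F\lesssim T^{1-2m}$. Let $\gamma>0$ be the supremum of the exponents $\gamma'$ with $\int^\infty t^{\gamma'-1}\mathcal N\,dt<\infty$. Suppose $\gamma<\min(2,2m-1)$. Put
\[
[g]=\int_1^\infty t^{\gamma+\eta-3}(1+t/R)^{-2\eta}g\,dt .
\]
Up to errors bounded by $C+C(\eta+\epsilon^2)[t^2\mathcal N]$, the relations \eqref{vir1} and \eqref{vir2} give
\[
[tD]=\tfrac{\gamma-2}2[I],\qquad[t^2K]=(\gamma-1)[tD],\qquad[I]=[G].
\]
With $\theta=2/(2-\gamma)$, and up to the same errors,
\[
0\le\Big[\int\chi(\Lambda u+\theta tu_t)^2\Big]=[G]+2\theta[tD]+\theta^2[t^2K]=-\frac\gamma{2-\gamma}[G].
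\]
So $[G]$, and then $[t^2K]$ and $[L]$, are bounded by the errors. For small $\eta$ and $\epsilon$ we get $[t^2\mathcal N]\le C$, uniformly in $R$. This contradicts the definition of $\gamma$.\qed

\begin{lemma}\label{neck}
Suppose the conclusion of Lemma \ref{loc} holds for $\Gamma_j$, with some $\alpha<1$. Suppose $|w|\lesssim t^{-\mu}$ where $r_j\approx t^\alpha$. If the far field of $w$ has degree $-n$ and $Y_{j\ell}\ne0$, then $\ell+1\le\max\big(1,\frac{n-\mu}{1-\alpha}\big)$.
\end{lemma}
\Pf Work in the rest frame, with $r=r_j$. Let $\sigma$ be a noninteger larger than that maximum, and $M=\lfloor\sigma\rfloor$. Let $v$ be $w$ cut off to the neck $t^\alpha\lesssim r\le\epsilon t$. We claim that
\begin{equation}\label{nk}
|w|\lesssim t^{\kappa-n}(t/r)^\sigma\quad\text{in the neck, for every }\kappa>0 .
\end{equation}
At both ends of the neck this holds by assumption. In the whole neck it holds for large $\kappa$. If it holds for some $\kappa$, then $|\Box v|\lesssim r^{-2}t^{\kappa'-n}(t/r)^\sigma$ for every $\kappa'>\max(\kappa-\delta,0)$.

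Let $\varphi$ be a normalized bump of size $R$, at time $t$ and at distance about $R$ from the axis. Apply Lemma \ref{runge}, translated in time and rescaled, to $\Psi=\ret\varphi$ and the axis. As $vH$ has compact support,
\[
\int v\varphi=\int(\Psi-H)\,\Box v .
\]
On a dyadic shell of radius $r$, $\Psi-H$ is supported in a set of measure $O(Rr^3)$. There it is $O(R^{-2}(r/R)^M)$ if $r\le R$, and $O(R^{-2}(r/R)^{M-1})$ if $r\ge R$. Since $M<\sigma<M+1$, the sum over shells is $O(t^{\kappa'-n}(t/R)^\sigma)$. By interpolation, \eqref{nk} holds with any exponent larger than $\kappa'$. Iteration proves the claim.

Finally, compare \eqref{nk} with Proposition \ref{far} at $r\approx t^{1-a'}$, for a small $a'>0$. This gives $\ell+1\le\sigma$ for the largest $\ell$ with $Y_{j\ell}\neq0$.\qed

\begin{corollary}\label{nogrow}
\begin{enumerate}
\item[(a)] $\phi$ has no growing term.
\item[(b)] If $m\ge2$, the far field of $Z_1u$ has no growing term.
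\item[(c)] If $\phi=\phi_1$, the far field of $Z_1u$ has only transient terms on $\Gamma_1$.
\end{enumerate}
\end{corollary}
\Pf If $m=1$, use Lemmas \ref{sharp}, \ref{loc} and \ref{neck} with $\alpha$ close to $\frac12$ and $\mu=\alpha/2$. We get $\ell+1<2$. If $m\ge2$, take $\alpha$ close to $0$ and $\mu=0$, and get $\ell+1\le n$. This proves (a) and (b).

For (c) with $m\ge2$, note that $\iint_{t\approx T,\,x\in\Sigma_1(t)}(Z_1u)^2\lesssim T^{1-\gamma}$ for all $\gamma<2$. By interpolation we may take $\mu$ close to $\frac12$, so $\ell+1\le n-1$. When $m=1$, the same argument applies after subtracting the Coulomb tail, by Lemma \ref{coul} in Appendix B.\qed

\section{Interacting multipoles radiate}
We now work in the rest frame of $\Gamma_1$, and take $w=\partial_tu$. Assume that $u$ and $w$ have far fields $\phi$ and $\psi$, of degrees $-m$ and $-n$. Put $N=4m+n-4$. For $F_0$ analytic near $\{s=0\}\setminus\{0\}$, define for small complex $\zeta$
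\begin{equation}\label{B}
B[F_0](\zeta)=\int_{S^2}F_0\big((\omega+\zeta\nu)\cdot\theta,\theta\big)(\nu\cdot\theta)^{N+1}d\theta .
\end{equation}
Let $b_j$ be the value of $y/s$ on $\Gamma_j$.

\begin{lemma}\label{rat}
There is $M$ such that, for every $\omega$, the function $B[\phi^4\psi]\prod_j(1-b_j\zeta)^M$ is a polynomial in $\zeta$ of degree less than $MJ$.
\end{lemma}
\Pf Here $F=5u^4w$ has leading term $F_0=5\phi^4\psi$, of degree $-N-4$. By \eqref{mom}, $a_i^{(i+1)}=c_is^{-N-2}+O(s^{-N-5/2})$. Hence
\[
s^{-i}a_i(s)=(\text{polynomial in }1/s)+B_is^{-N-1}\log s+O(s^{-N-1}),
\]
with $B_i=0$ for $i\le N$. For $i=N+1+l$, the function $\Phi=y^i\partial_t^l((1-\chi)F_0)$ has degree $-3$. Its integral over $\{t=s+\omega\cdot x,\ |x|\le R\}$ is $\mathsf b\log(R/s)+\text{const}+o(1)$ as $R\to\infty$, where $\mathsf b=\int_{S^2}\Phi(\omega\cdot\theta,\theta)d\theta$. Differentiating $N+2$ times in $s$ gives $c_i=(-1)^{N+1}(N+1)!\,\mathsf b$. So $B_i=\mathsf b/l!$, that is, $\sum_lB_{N+1+l}\zeta^l=B[F_0](\zeta)$.

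Let $P(b)=\sum P_ib^i$ be divisible by $\prod_j(b-b_j)^M$. Then $\sum P_is^{-i}a_i$ is the integral of $\chi F\,P(y/s)$ over the null plane. For large $M$ this is $O(T^{-N-1})$ after smooth averaging over $s\approx T$. Indeed $|F|\lesssim|X|^{-N-4}\vartheta^{-C}$ for $\vartheta\ge|X|^{-a}$, and the thinner tubes are treated as in \eqref{formula}. Therefore $\sum P_iB_i=0$ for all such $P$. This linear recurrence is the assertion.\qed

\smallskip
For $k\in S^2$, let $\mu_j=(1-\beta_j\cdot k)/\sqrt{1-|\beta_j|^2}$ and $k_j$ be the time and space components of $(1,k)$ in the rest frame of $\Gamma_j$. Thus $\mu_1=1$. For $j\ne1$, the sets $\{\mu_j=0\}$ are distinct irreducible conics in the complex sphere.

\begin{lemma}\label{data}
Every multipole field $\psi$ of degree $-n$ can be written, for $|t|<|x|$, as
\[
\psi=\int_{S^2}\delta^{(n-1)}(t-x\cdot k)\,g(k)\,dk,\qquad g=\text{polynomial}+\sum_j(R_j+p_j\log\mu_j).
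\]
Here $R_j$ and $p_j$ are combinations, with nonzero coefficients, of the functions $Y_{j\ell}(k_j)\mu_j^{n-2-\ell}$, with $\ell\ge n-1$ and $\ell\le n-2$ respectively. Moreover $\sum_jp_j=0$.
\end{lemma}
\Pf Use $\frac{f(\tau+r)-f(\tau-r)}r=\frac1{2\pi}\int_{S^2}f'(\tau-x\cdot k)dk$, with $f$ supported in $[0,\infty)$ and equal to $s^{\ell+1-n}$ for $s>0$. Applying $Y_{j\ell}(\nabla)$ produces $f^{(\ell+1)}$. This is a nonzero multiple of $\delta^{(n-1)}$ if $\ell\ge n-1$. Otherwise it is a nonzero multiple of the finite part of $s_+^{-n}$, plus a multiple of $\delta^{(n-1)}$.

On changing frames, the argument $s$ becomes $s/\mu_j$ and the measure is multiplied by $\mu_j^{-2}$. The finite part acquires a term $\log\mu_j\,\delta^{(n-1)}$. We obtain the stated formula, plus a constant times $\int(t-x\cdot k)_+^{-n}\sum_jp_j(k)\,dk$. The latter blows up on the past light cone unless $\sum p_j=0$. As $\psi$ is smooth there, the lemma follows.\qed

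\smallskip
From now on assume that $\phi_1\ne0$ is stationary. So $\phi_1=Y(x)|x|^{-2\ell_1-1}$, with $Y$ harmonic of degree $\ell_1=m-1$. Let $\D=\sqrt{-\Delta_{S^2}+1/4}$, with eigenvalues $\lambda=l+\frac12$. The operator $\mathcal T_0$ on $S^2$ with kernel $|k-k'|$ is a nonzero multiple of $\D^{-1}(\D^2-1)^{-1}$. By the Funk--Hecke formula,
\[
\int_{S^2}Y(\theta)^4|\theta\cdot q|^{4m-3}d\theta=P(q)|q| ,
\]
where $P$ is a homogeneous polynomial of degree $4\ell_1$. On the null cone $q\cdot q=0$ it equals $cY^4$, with $c\ne0$. Let $\mathcal T$ be the operator with kernel $P(k-k')|k-k'|$. If $\psi$ is represented by $g$ as in Lemma \ref{data}, then
\begin{equation}\label{T}
B[\phi_1^4\psi](\zeta)=c\,\partial_\zeta^{N+1}(\mathcal Tg)(\omega+\zeta\nu),\qquad c\ne0 .
\end{equation}
Indeed, let $\Phi(t,\theta)=\int|t-\theta\cdot k'|^{4m-3}g(k')dk'$. It extends analytically from $|t|\le1$ and satisfies $\partial_t^{N+1}\Phi=c\psi$. Moreover $\mathcal Tg(k)=\int Y(\theta)^4\Phi(\theta\cdot k,\theta)d\theta$, and the line $\omega+\zeta\nu$ lies in the complex sphere.

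\begin{proposition}\label{trans}
Suppose $\phi=\phi_1$. Then $\psi$ has no transient term. If $m=1$, then $\psi_j=0$ for all $j\ne1$.
\end{proposition}
\Pf Call a function on $S^2$ \emph{elementary} if, near a generic line $\omega+\zeta\nu$, it has the form $R+\sum R_j'\log\mu_j$. Here $R$ and $R_j'$ are rational in $\zeta$ and analytic in a transversal parameter. This class is stable under differential operators with polynomial coefficients. By Lemma \ref{rat} and \eqref{T}, $\mathcal Tg$ is elementary.

\emph{Step 1.} A coordinate function $k_i$ changes the degree of a spherical harmonic by $\pm1$. It follows that, for any function $f$,
\begin{equation}\label{comm}
k_if(\D)=\frac{f(\D-1)+f(\D+1)}2\,k_i+\frac{f(\D-1)-f(\D+1)}{4\D}\big([\D^2,k_i]+k_i\big).
\end{equation}
If $f$ is odd, so are both coefficients. Now $\mathcal T$ is a sum of terms $q\,\mathcal T_0\,q'$, with $q,q'$ polynomials. So \eqref{comm} gives
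\[
\Pi_0(\D^2)\,\mathcal T=\D\,\mathcal Q ,
\]
where $\mathcal Q$ is a differential operator with polynomial coefficients. The polynomial $\Pi_0$ vanishes only at squares of integers, so $\Pi_0(\D^2)$ is invertible. When $m=1$ we can take $\mathcal Q$ to be a nonzero constant.

Let $\mathcal S$ be the space of $h$ such that $\Pi(\D^2)\D h$ is elementary for some polynomial $\Pi\ne0$. It contains $\mathcal Qg$ and the polynomials. It is stable under the rotation fields. It is also stable under multiplication by $k_i$. To see this, use the adjoint of \eqref{comm} with $f(\lambda)=\lambda\tilde\Pi(\lambda+1)\tilde\Pi(\lambda-1)$, where $\tilde\Pi(\lambda)=\lambda^2\Pi(\lambda^2)$. Both coefficients are then odd polynomials divisible by $\Pi(\lambda^2)$.

\emph{Step 2: $\mathcal Qg$ is a polynomial.} Suppose not. A polynomial in $\D^2$ which kills the coefficients $\mathcal Qp_j$ of the logarithms turns $\mathcal Qg$ into a rational function. That function still has infinitely many spherical harmonics, so it is not a polynomial. Multiplying by powers of the $\mu_l$, we find in $\mathcal S$ a function with a simple pole on one conic and no other pole.

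Choose axes so that this conic is $\{k_3=z\}$, with $z>1$. Isolate one azimuthal mode, and multiply by a power of $k_1\mp ik_2$. We get $(z-k_3)^{-1}\in\mathcal S$. Write $v=k_3$. Heine's formula $(z-v)^{-1}=\sum(2l+1)Q_l(z)P_l(v)$ and the generating function of the $P_l$ give
\[
\D^{-1}\frac1{z-v}=\int_z^\infty\frac{d\xi}{\sqrt{(\xi^2-1)(\xi-z)(\xi-v)}}=:\mathcal I(v).
\]
So $\mathcal P\mathcal I$ is elementary, where $\mathcal P=\Pi(\D^2)\D^2$ is a nonzero polynomial in the Legendre operator. The variation of $\mathcal I$ around $v=z$ is a complete elliptic period. Its image under $\mathcal P$ is therefore rational. The monodromy of the two periods is irreducible, so $\mathcal P$ annihilates both. But one of them has a logarithmic singularity at $v=z$, which is a regular point of $\mathcal P$. This is a contradiction.

\emph{Step 3.} If $m=1$, Step 2 says that $g$ is a polynomial. Hence $\psi_j=0$ for $j\ne1$.

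In general Step 2 gives $\mathcal Qp_j=0$, and so $\mathcal Tp_j=0$, for $j\ne1$. Suppose $p_j\neq0$, and let $p$ be its top spherical harmonic, of degree $l$. Expand $P(k-k')$ binomially. The component of $\mathcal Tp_j$ of degree $l+4\ell_1$ is the top component of $Y^4p$, multiplied by a nonzero constant and by the difference of order $4\ell_1$ of $1/((\lambda-1)\lambda(\lambda+1))$ at $\lambda=l+\frac12$. That difference is a nonzero multiple of $1/((\lambda-1)\lambda\cdots(\lambda+4\ell_1+1))$. The top component of $Y^4p$ is nonzero because the null cone is irreducible. This is a contradiction. So $p_j=0$ for $j\ne1$, and $p_1=0$ since $\sum p_j=0$.\qed

\begin{proposition}\label{stat}
Suppose that $\phi$ and $\psi$ have only stationary terms, and that $\psi_1=0$. Then $B[\phi^4\psi]$ is not rational for generic $\omega$.
\end{proposition}
\Pf Write $\phi^4\psi=\sum_{j\ne1}\phi_1^4\psi_j+F_1$. Each monomial of $F_1$ contains $\phi_1$ to a power at most $3$. Fix $j$ with $\psi_j\ne0$.

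\emph{Step 1. Periods.} For each monomial, \eqref{B} is the integral of an algebraic $2$-form over a compact cycle in the plane $\{s=\zeta y\}\subset\mathbb{CP}^3$. The form is singular only on the quadrics $\{r_l^2=0\}$. So the integral continues analytically along all paths avoiding a finite set of $\zeta$; see \cite{Ph}.

Let $U_i$ be the direction of $\Gamma_i$. Consider the planes whose null normal $\mathbf k$ is orthogonal to $U_i$. They form a one parameter family, whose characteristic lines are $\mathcal L_{\mathbf k}=\operatorname{span}(U_i,\mathbf k)$. By the parametric transversality theorem, a generic member is transversal, off $\mathcal L_{\mathbf k}$, to all strata of a resolution of the arrangement of quadrics.

In the rest frame of $\Gamma_i$, write $U_l=(\gamma_l,\mathbf u_l)$ and $\mathbf k=(0,\nu)$. The quadric $l\ne i$ meets $\mathcal L_{\mathbf k}$ at the points $U_i+a\mathbf k$ with $a=(\gamma_l\pm1)/(\mathbf u_l\cdot\nu)$. For generic $\nu$ these points are simple and mutually distinct, and $a\ne0,\infty$. Taking $i=j$, we see that for generic $\omega$ the terms $B[\phi_1^4\psi_l]$, $l\ne j$, have no branch point at $\zeta=1/b_j$.

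\emph{Step 2. Every branch of $B[F_1]$ is $O(|\zeta|^{3\ell_1-N-1}\log^C|\zeta|)$ as $\zeta\to\infty$ along a ray.} Put $\zeta=\delta^{-2}$. Use homogeneous coordinates $(s,\bar y,x_\omega)$ on the plane $y=\delta^2s$, where $x_\omega=\omega\cdot x$. Then $B[F_1]$ is $\delta^{2N+4}$ times a period of $F_1s^{N+1}\Omega$, where $\Omega$ is the standard form on $\mathbb{CP}^2$. Also $r_1^2=x_\omega^2+\delta^2s\bar y$.

Blow up $\{x_\omega=\delta=0\}$ in the family $\mathbb{CP}^2\times\{|\delta|<\delta_0\}$, by setting $x_\omega=\delta x'$. The new family is semistable. The first quadric meets its central fibre in the smooth curve $x'^2+s\bar y=0$ of the exceptional component. By Step 1 with $i=1$, after resolving the other quadrics, the singular divisor has normal crossings with the central fibre.

On the exceptional component $\phi_1=O(\delta^{-2\ell_1-1})$ and $dx_\omega=\delta\,dx'$. So $\delta^{6\ell_1+2}F_1s^{N+1}\Omega$ is a bounded relative logarithmic form away from the singular divisor. Periods of such a form grow at most like a power of $|\log\delta|$. Indeed, a cycle can be transported at a fixed distance from that divisor, with its logarithmic area bounded by such a power; cf.\ \cite{St}. This proves the claim.

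\emph{Step 3. The variation of $B[\phi_1^4\psi_j]$ around $1/b_j$.} Choose axes so that $\{\mu_j=0\}=\{k_3=z\}$, with $z>1$, and write $v=k_3$. The function representing $\psi_j$ is a multiple of $Y_{j,n-1}(k_j)/\mu_j$. Modulo polynomials, it is a nonzero finite combination $\sum c_ih_i$ of the functions
\[
h_i=(k_1\pm ik_2)^{|i|}/(z-v),\qquad \pm=\operatorname{sgn}i .
\]
Its product with any polynomial is again such a combination.

To compute $\mathcal T_0h_i(k)$, integrate first over the circles $k'\cdot k=\xi$. Divide the numerator by $z-k_3'$, and use
\[
\oint\frac{d\alpha}{z-k_3'}=\frac{2\pi}{\sqrt\Delta},\qquad \Delta=(\xi-vz)^2-(v^2-1)(z^2-1),
\]
where $\alpha$ is the angle on the circle. Up to a rational function of $k$, we get
\[
\mathcal T_0h_i=\pi(k_1\pm ik_2)^{|i|}\int_{-1}^1\frac{\sqrt{2-2\xi}}{\sqrt\Delta}\,E_i\,d\xi,\qquad E_i=\sum_\pm\Big(\frac{vz-\xi\pm\sqrt\Delta}{v^2-1}\Big)^{|i|}.
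\]
For $-1<v<z$ we have $\Delta>0$ on $[-1,1]$. At $v=z$, the root $\xi_-=vz-\sqrt{(v^2-1)(z^2-1)}$ touches the endpoint $\xi=1$. So the variation around $v=z$ is a nonzero constant, independent of $i$, times
\[
(k_1\pm ik_2)^{|i|}\int_1^{\xi_-}\frac{\sqrt{\xi-1}}{\sqrt\Delta}\,E_i\,d\xi .
\]
This is analytic along $v>z$, and there \emph{the integrand is positive}. Rescaling $\xi$ by $v$ shows that it equals $(k_1\pm ik_2)^{|i|}v^{1/2-|i|}\kappa_i(1/v)$, with $\kappa_i$ analytic near $0$ and $\kappa_i(0)>0$.

On the line $k=\omega+\zeta\nu$, the variable $v$ is affine in $\zeta$. The term $P(k)$ in $P(k-k')$ has higher degree in $k$ than the other terms. So, as $\zeta\to\infty$ with $v$ real, the variation of $\mathcal T$ applied to the function representing $\psi_j$ is
\[
\zeta^{4\ell_1+1/2}\Big(c\,Y(\nu)^4\,\nu_3^{1/2}\sum_ic_i\kappa_i(0)\Big(\frac{\nu_1\pm i\nu_2}{\nu_3}\Big)^{|i|}+O(\zeta^{-1})\Big),
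\]
with a convergent expansion in $1/\zeta$. The sum is a nonzero Laurent polynomial on the conic of null directions $\nu$. By \eqref{T}, for generic $\omega$ the variation of $B[\phi_1^4\psi_j]$ has exact size $|\zeta|^{4\ell_1-N-1/2}$.

\emph{Step 4.} Continue all terms along the ray on which $v$ is real and increasing, with small detours around singular points. If $B[\phi^4\psi]$ were rational, the variation in Step 3 would be a difference of two branches of $B[F_1]$, by Step 1. This contradicts Step 2, because $4\ell_1-\frac12>3\ell_1-1$.\qed

\section{Proof of main result}
\begin{lemma}\label{uc}
Let $w$ and $V$ be smooth, with $\Box w=Vw$. Suppose that, on $\{|x|\ge|t|-2\}$, $V=O(|x|^{-4})$ and $w,\partial w=O(|x|^{-\infty})$ as $|x|\to\infty$. Then $w\equiv0$.
\end{lemma}
\Pf Let $q=(|x|+2)^2-t^2$. We use the theorem of Alexakis, Schlue and Shao for Minkowski space \cite[Section 2.1]{ASS}. It states that a solution on $\{q>q_0\}$, with $V=O(q^{-1-\eta})$ for some $\eta>0$, which vanishes to infinite order at infinity together with its first derivatives, vanishes on $\{q>q_1\}$ for some $q_1$.

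Consequently $g=(|x|+1)^2-t^2$ is proper on $\operatorname{supp}w\cap\{g\ge1\}$. Suppose that it has a maximum larger than $1$ there. At that point $x\ne0$, and the level set of $g$ is timelike. Along tangent null lines, $g''=2(1-t^2/(|x|+1)^2)/|x|>0$. So the level set is strongly pseudoconvex. H\"ormander's theorem \cite[Chapter 28]{Ho} gives $w=0$ near that point, a contradiction. Thus $w=0$ for $|x|>|t|$. Its Cauchy data vanish, and $w\equiv0$.\qed

\smallskip\noindent{\bf Proof of Theorem \ref{th}.} Smoothness is Proposition \ref{reg}. By Lemma \ref{uc} and Proposition \ref{far}, $u$ has a far field $\phi$. It has no growing term, by Corollary \ref{nogrow}. By the relation $\sum p_j=0$ in Lemma \ref{data}, transient terms cannot occur at only one velocity. When $m=1$ there are none.

Assume that $\phi$ has no transient term, and label the rays so that $\phi_1\ne0$. Work in the rest frame of $\Gamma_1$ and let $w=\partial_tu$. If the first alternative of Proposition \ref{far} holds for $w$, then $w\equiv0$ by Lemma \ref{uc}, and $u$ is a solitary wave. Suppose instead that $w$ has a far field $\psi\ne0$.

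If $\phi\ne\phi_1$, then $\psi=\partial_t\phi=\sum_{j\ne1}\partial_t\phi_j$. This field has only stationary terms, and $\psi_1=0$. Proposition \ref{stat} contradicts Lemma \ref{rat}.

If $\phi=\phi_1$, then $\psi$ has no transient term, by Proposition \ref{trans}. Corollary \ref{nogrow}(c) then gives $\psi_1=0$. When $m=1$, Proposition \ref{trans} also gives $\psi_j=0$ for $j\ne1$, which is impossible. When $m\ge2$, all terms of $\psi$ are stationary by Corollary \ref{nogrow}(b). Again Proposition \ref{stat} contradicts Lemma \ref{rat}.\qed

\smallskip\noindent{\bf Proof of Corollary \ref{cor}.} Suppose that both radiations vanish, so that $u$ is nonradiative. Let $\phi_*$ be the sum of the leading tails of those solitary waves for which $m(Q^i)$ is least.

A sum of the form \eqref{mult} is determined by its Cauchy data on $\{t=0,\ x\ne0\}$, by finite speed of propagation and analyticity. The sum in turn determines its terms, through its singularities on the rays. Hence $\phi_*$ has nonzero Cauchy data. By hypothesis these are the leading part of $\vec u(0)$ at infinity. So $\phi=\phi_*$, which has no transient term. Theorem \ref{th} applies.\qed

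\section{Appendix A. The elliptic problem}
Let $f$ be as in the proof of Proposition \ref{poly}.

\begin{lemma}\label{ell}
There is $C$ such that $|u(X)|\le C\,t^{-1/2}f(t)^{1/2}(d(X)/t)^{-C}$ for large $t$ and $|x|\le\beta_*t$. Here $\beta_*<1$ is chosen so that this cone contains the future part of $\{\vartheta\le2\epsilon_1\}$.
\end{lemma}
\Pf By a diagonal argument, it suffices to find $C$ along a subsequence of any sequence $t_n\to\infty$. We take the subsequence from Theorem A. Put $v_n(\xi)=t_n^{1/2}u(t_n,t_n\xi)$, $\delta_n=d(t_n,t_n\xi)/t_n$ and $f_n=f(t_n)$. Then
\[
\Delta v_n-(\xi\cdot\nabla+\tfrac12)(\xi\cdot\nabla+\tfrac32)v_n+v_n^5=g_n ,
\]
where $g_n$ is linear in $Su$ and its first derivatives. By interpolation, $|g_n|\lesssim f_n^{1/2}\delta_n^{-C_0}$ for some fixed $C_0$.

Let $\xi_i$ and $\lambda_i$ be the centers and scales of the bubbles, divided by $t_n$. A \emph{vertex} is a sequence of balls $B(\xi_i,\lambda_i+\lambda_l+|\xi_i-\xi_l|)$, where the bubbles $i$ and $l$ have the same velocity and $i=l$ is allowed. We identify two vertices if their radii are comparable and the distance between their centers is at most of that order. After passing to a subsequence, the vertices $\mathsf v=B(\xi_{\mathsf v},r_{\mathsf v})$ form a finite forest under inclusion. Moreover $\delta_n\approx\min_{\mathsf v}(r_{\mathsf v}+|\xi-\xi_{\mathsf v}|)$. Put
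\[
\mathcal W_n=\prod_{\mathsf v}(r_{\mathsf v}+|\xi-\xi_{\mathsf v}|)^{M_{\mathsf v}},\qquad M_{\mathsf v}\ge C_0 .
\]
It suffices to choose the $M_{\mathsf v}$ so that $\mathcal W_n|v_n|\lesssim f_n^{1/2}$.

Suppose this bound fails. Rescale by $\delta_n$ around a maximum point of $\mathcal W_n|v_n|$, and normalize the value there. By elliptic estimates we obtain a nonzero limit $v_\infty$, which solves a homogeneous linear equation off finitely many points. There are three cases.

If $\delta_n\not\to0$, the limit equation is elliptic with analytic coefficients. The limit vanishes where $\vartheta>\epsilon_1$, because $\mathcal F\le f^2$. So $v_\infty=0$.

If $\delta_n\to0$ and the rescaled ball is not a vertex, there is a largest vertex $\mathsf v$ inside it. After a linear change of variables, $v_\infty$ is harmonic in $\R^3\setminus\{0\}$. It is bounded by $C|y|^{-M}$, where $M$ is the sum of the exponents of $\mathsf v$ and of the vertices below it. If $M$ is not an integer, then $v_\infty=0$.

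If the ball is a vertex $\mathsf v$, then $\Delta v_\infty+Q^4v_\infty=0$, where $Q$ is a profile or $0$. The orders of the poles of $v_\infty$ are bounded in terms of the exponents below $\mathsf v$, and $v_\infty=O(|y|^{-M_{\mathsf v}})$ at infinity. The solutions with such poles which tend to $0$ at infinity form a finite dimensional space. By the Kelvin transform and analyticity, no nonzero element vanishes to infinite order at infinity. So $v_\infty=0$ if $M_{\mathsf v}$ is large enough.

Choosing the exponents from the leaves to the roots, we reach a contradiction in every case.\qed

\section{Appendix B. Subtracting a Coulomb tail}
\begin{lemma}\label{coul}
Suppose that $\phi=\mathsf c/r$ in the rest frame of $\Gamma_1$. Let $W$ be the radial stationary solution with $W=\mathsf c/r+O(r^{-3})$, and put $z=u-W$. Then the quantity $\mathcal N$ formed with $z$ satisfies $\langle\mathcal N\rangle_T\lesssim T^{-\gamma}$ for all $\gamma<2$. The conclusion of Lemma \ref{loc} holds for $\Gamma_1$ with every $\alpha>0$.
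\end{lemma}
\Pf Form $K$, $L$ and $G$ with $z$, and set $D=D[u]$ and $I=I[u]-I[W]$. Below, $\kappa>0$ is arbitrary. By Proposition \ref{far}, $\partial^\alpha z=O(t^{-2+\kappa-|\alpha|})$ on the support of $\nabla\chi$. The boundary terms containing only $W$ cancel, because $W$ is a solution. So \eqref{vir1} holds with $\mathcal F$ replaced by $t^{-2+\kappa}$.

By the H\"older and Hardy inequalities,
\[
\int\chi|x|^2\big(|W||z|^5+W^4z^2\big)+\int\chi|x|\,|u^5-W^5|\lesssim1+L^{3/4}.
\]
Here we used $\int\chi|x||z|^5\le(\int\chi|x|^2z^6)^{1/2}(\int\chi z^4)^{1/2}$. So \eqref{vir2} holds for $z$ with additional errors $O(t^\kappa+L^{3/4})$. With $A=\int\chi z\Lambda W$, integration by parts gives
\[
I=I[z]-2A+O(t^\kappa+L^{3/4}),\qquad D=D[z]+A'+O(t^{-1+\kappa}).
\]
Let $\bar z$ be the spherical mean of $z$. Since $\Lambda W=-\mathsf c/(2r)+O(\min(r^{-1},r^{-3}))$, we have $|A|\lesssim1+\int_0^{2\epsilon t}|r\bar z|\,dr$. The function $r\bar z$ solves a one dimensional wave equation with source $r\,\overline{(u^5-W^5)}$. Integrate it inward from $r=2\epsilon t$, and average in time. This bounds averages of $|A|$ by averages of $t^\kappa+\int_{r\le2\epsilon t}|x||u^5-W^5|$. So $A=O(t^\kappa+L^{3/4})$ on average.

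In the proof of Lemma \ref{sharp} with $\gamma<2$, all the new errors are at most $C_\eta+\eta[L]$. That proof therefore gives the first claim. The proof of Lemma \ref{loc} now applies, since $u_t=z_t$ and $W=O(1/r)$.\qed

\end{document}
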